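\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\PP{\mathbb{P}}\def\CC{\mathbb{C}}\def\ZZ{\mathbb{Z}}\def\QQ{\mathbb{Q}}
\def\cC{\mathcal{C}}\def\cD{\mathcal{D}}\def\cG{\mathcal{G}}\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}\def\cM{\mathcal{M}}\def\cN{\mathcal{N}}\def\cO{\mathcal{O}}
\def\cQ{\mathcal{Q}}\def\cS{\mathcal{S}}
\def\II{\mathrm{II}}\def\hT{\widehat{T}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title{Discriminants of small degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
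\maketitle

\begin{abstract}
We show that a smooth complex projective variety whose dual is a hypersurface of degree $d^*$ has dimension at most $9(d^*-1)$, unless it is a quadric fibration. The Freudenthal variety $E_7/P_7$ attains this bound. It follows that, quadric fibrations aside, the smooth varieties of any given codegree form finitely many families, all dimensions taken together. We also show that the dual hypersurface of a smooth variety other than a quadric is singular in codimension at most ten, which is again optimal.
\end{abstract}

\section{Introduction}

The hyperplanes tangent to a smooth variety $X\subset\PP^N$ form its dual variety $X^\vee\subset\check\PP^N$. This is usually a hypersurface, and its equation is then the discriminant of $X$. The degree $d^*$ of $X^\vee$ is called the \emph{codegree} of $X$, and $\df X=\codim X^\vee-1$ is called its \emph{defect}. We refer to \cite{GKZ,Te} for the general theory.

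The classical formula for the codegree is an alternating sum of Chern numbers, from which lower bounds are hard to extract. The codegree tends to be very large, but Lie theory provides striking exceptions. Benedetti and Manivel \cite{BM} explained a series of them through the little Weyl groups of graded Lie algebras: for instance, the $28$-dimensional spinor variety has codegree only $240$. More extreme are the Cayley plane, of dimension $16$ and codegree three, and the Freudenthal variety $E_7/P_7\subset\PP^{55}$, of dimension $27$ and codegree four. One would like to know how far this phenomenon can go.

Only quadrics have codegree two, and Zak classified the smooth varieties of codegree three \cite[Chapter IV]{Z1}. For codegree four there is a conjectural list \cite{Z2}, which is alluded to in \cite{BM}; Ye recently settled the Legendrian case \cite{Ye}. In arbitrary codegree there are results in dimension at most three, and there is Segre's inequality $d^*\ge 2(N+1)/(\dim X+2)$, valid when $X^\vee$ is a hypersurface with nonzero Hessian; see \cite{Se,Z2,FL}. This inequality bounds $N$ once $\dim X$ is known. To our knowledge the literature contains no general bound on $\dim X$ itself.

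Some exceptions have to be allowed, since the product of a line and a smooth quadric always has codegree four. We call $X$ a \emph{quadric fibration} if there is a morphism $\varphi:X\to Y$ onto a normal projective variety, possibly a point, whose general fiber is a smooth quadric of dimension $\tau>0$, and such that $K_X\otimes\cO_X(\tau)$ is the pull-back of an ample line bundle. We prove that there are no other exceptions.

\begin{theorem}\label{thm_intro}
Let $X\subset\PP^N$ be a smooth complex projective variety whose dual is a hypersurface of degree $d^*\geq 2$. Then
$$\dim X\le 9(d^*-1),$$
unless $X$ is a quadric fibration over a base of dimension at most $\frac92(d^*-2)$.
\end{theorem}

Equality holds for the Freudenthal variety. A more precise statement, which also covers positive defect, is given in Section \ref{sec_main}. We deduce the following two results.

\begin{coro}\label{cor_finite}
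Fix $d^*$. The smooth nondegenerate varieties $X\subsetneq\PP^N$ of codegree $d^*$ that are not quadric fibrations, with $\dim X$ and $N$ arbitrary, form finitely many families.
\end{coro}

\begin{coro}\label{cor_sing}
If $X$ is smooth, is neither a linear space nor a quadric, and $X^\vee$ is a hypersurface, then $X^\vee$ has a nonempty singular locus of codimension at most ten in $X^\vee$.
\end{coro}

The proof compares two divisors on the conormal variety. One is defined by the second fundamental form and has relative degree $\dim X$. The other is defined by the gradient of the discriminant and has relative degree $d^*-1$. The first can exceed nine times the second only along a divisor swept out by quadrics of dimension at least ten, and we show that such quadrics force a fibration.

Several ingredients have a history. Studying a hypersurface through its Hessian and its dual goes back to Segre and Zak \cite{Se,Z2}. The self-duality of the normal bundle of a contact locus is due to Ein \cite{Ein}, and the repeated passage to the variety of lines through a point comes from Russo \cite{Ru}. Section \ref{sec_degen} is in the spirit of the work of Andreatta--Wi\'sniewski and Takagi on extremal contractions \cite{AW,Ta}. Fedorov \cite{Fe} recently completed the classification of smooth varieties with smooth dual; like him, we combine a Chern character identity with results of Araujo--Castravet and Hwang.

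\medskip
\paragraph{\bf Outline of the paper.}
Section \ref{sec_prelim} lists the known theorems that we use. In Section \ref{sec_conormal} we describe the divisors of the conormal variety that are contracted in $X^\vee$. Section \ref{sec_char}, which is independent of it, characterizes quadrics by their first two Chern classes. Section \ref{sec_quadrics} applies this to the contracted divisors swept out by large quadrics. The main results are proved in Section \ref{sec_main}, and Section \ref{sec_examples} contains examples and open questions.

\section{Preliminaries}\label{sec_prelim}

We work over $\CC$, and varieties are irreducible. Projective spaces parametrize lines. For a smooth variety $M\subset\PP(V)$ with hyperplane class $H$, we denote by $\hT_M\subset V\otimes\cO_M$ the bundle of affine tangent spaces. If $\Pic M=\ZZ H$, we define $a(M)\ge0$ by $c_1(\hT_M)=-a(M)H$, so that $-K_M=(\dim M+1-a(M))H$.

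\subsection{Subvarieties of small codimension}
We will need the following results.

\begin{enumerate}
\item[(A)] (Barth--Larsen, see \cite[\S3.2]{La}.) A smooth projective subvariety of dimension $d$ and codimension $c$ has the integral cohomology of the ambient projective space in degrees $\le d-c$. If $d-c\ge2$, its Picard group is $\ZZ H$.
\item[(B)] (Grothendieck \cite[Exp.~XII]{SGA}.) A projective hypersurface of dimension at least three, singular or not, has Picard group $\ZZ H$.
\item[(C)] (Faltings \cite{Fa}, see also \cite{Ly}.) If $\Phi\subset\PP^w$ is any subvariety of codimension two, then $\PP^w\setminus\Phi$ has coherent cohomological dimension at most $w-\lfloor w/2\rfloor$. By the algebraic de Rham theorem and duality, $H^i(\PP^w,\Phi;\QQ)=0$ for $i<\lfloor w/2\rfloor$. So for $w\ge12$, the spaces $H^2(\Phi,\QQ)$ and $H^4(\Phi,\QQ)$ are spanned by $H$ and $H^2$.
\item[(D)] (Zak \cite{Z1}.) A smooth nondegenerate variety of dimension $d$ and codimension $c\geq1$ has defect at most $c-1$. If $d>2c-4$, its secant lines fill the ambient space.
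\item[(E)] (de Cataldo--Migliorini \cite{dCM}.) Let $f$ be a birational morphism from a smooth projective fourfold to a projective variety, mapping no divisor to a point or a curve. Then $f$ is semismall, and the Hodge--Riemann relations hold for the pull-back of an ample class. In particular, a nonzero effective $2$-cycle with finite image has positive self-intersection.
\end{enumerate}

\subsection{Lines through a general point}\label{sec_lines}
Let $M$ be smooth of dimension $d$, and let $z\in M$ be general. The lines of $M$ through $z$ form a smooth subscheme $\cL(M)\subset\PP(T_zM)$, contained in all the quadrics of the second fundamental form. Each such line $\ell$ has normal bundle $\cO(1)^i\oplus\cO^{d-1-i}$, with $i=-K_M\cdot\ell-2$. The affine tangent space to $\cL(M)$ at $\ell$, modulo $T_z\ell$, is the fiber of $\cO(1)^i$ at $z$. See \cite[\S1]{Hw}.

\begin{enumerate}
\item[(F)] (Hwang \cite[Theorem 2.5]{Hw}.) If $\Pic M=\ZZ H$ and $d\ge2a(M)+1$, then $M$ is covered by lines, and $\cL(M)$ is irreducible and nondegenerate, of codimension $a(M)$.
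\item[(G)] (Araujo--Castravet \cite{AC}.) In the situation of (F), if $\ch_2(T_M)=\gamma H^2$, then $-K_{\cL(M)}\equiv(\gamma+\frac12\dim\cL(M))H$. Consequently, if $2\ch_2(\hT_M)=-H^2$ and $\Pic\cL(M)=\ZZ H$, then $a(\cL(M))=(a(M)+1)/2$.
\item[(H)] (Beltrametti--Sommese--Wi\'sniewski \cite{BSW}.) Suppose that $M$ is covered by deformations of a line $\ell$ with $\tau=-K_M\cdot\ell>d/2+1$. Then $\ell$ spans an extremal ray, and $K_M+\tau H$ is the pull-back of an ample line bundle by its contraction. The general fiber is a Fano manifold of index $\tau$, which has Picard number one by \cite{Wi}.
\item[(I)] (Kobayashi--Ochiai \cite{KO}.) If $-K_M=dH$, then $M$ is a quadric.
\end{enumerate}

\section{The conormal variety}\label{sec_conormal}

In this section $X\subset\PP^N$ is smooth of dimension $n\geq1$, and $X^\vee=\{F=0\}$ is a hypersurface of degree $d^*$. Enlarging $\PP^N$ replaces $X^\vee$ by a cone over it. So we may and do assume that $\codim X\ge3$; we do not require $X$ to be nondegenerate.

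\subsection{Two divisors}
The conormal variety $I$ is the set of pairs $(x,\xi)$ with $\xi$ a hyperplane tangent to $X$ at $x$. The projection $p:I\to X$ is a projective bundle. By biduality $\pi:I\to X^\vee$ is birational. Let $h$ and $L$ be the pull-backs of the hyperplane classes of $\PP^N$ and $\check\PP^N$.

At $(x,\xi)$, the differential $d\pi$ takes values in the tangent space of the hyperplane $x^\perp\subset\check\PP^N$, and it is injective on the vertical tangent space. The induced map on the quotients is the second fundamental form
$$\II_\xi:T_xX\longrightarrow T_x^*X\otimes\cO(h+L).$$
In particular $\ker d\pi\cong\ker\II$. We let $R$ be the divisor of $\det\II$.

By biduality again, $dF(\xi)=G\cdot x$ for a nonzero section $G$ of $(d^*-1)L-h$. We let $D$ be the divisor of $G$. Its support is the preimage of the singular locus of $X^\vee$.

For a prime divisor $E\subset I$, let $m=m(E)$ and $g=g(E)$ be its multiplicities in $R$ and $D$. Let $\deg_pE$ be its degree on the fibers of $p$, which is positive exactly when $E$ dominates $X$. Then
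\begin{equation}\label{eq_count}
n=\sum_E m(E)\deg_pE,\qquad d^*-1=\sum_E g(E)\deg_pE .
\end{equation}
We also put $\delta=\delta(E)=\dim E-\dim\pi(E)$, so that $\pi(E)$ has codimension $\delta+2$ in $\check\PP^N$.

\begin{lemma}\label{lem_smith}
If $\II$ has corank $r$ at a general point of $E$, then $m\le rg\le(\delta+1)g$.
\end{lemma}

\begin{proof}
The rank of $d\pi$ is at least $\dim\pi(E)$, so $r\le\delta+1$. Let $\sigma$ be a local equation of $E$, and put $d\pi$ in Smith normal form over $\cO_{I,E}$. It has $r$ elementary divisors $\sigma^{k}$ with $k>0$, and their exponents add up to $m$. For each of them there is a vector field $v$, nonzero along $E$, such that $\sigma^k$ divides $d\pi(v)$. Then $dp(v)\neq0$ along $E$. In affine charts, differentiating $dF(\xi)=Gx$ gives
$$d^2F(\xi)\,d\pi(v)=v(G)\,x+G\,dp(v).$$
Taking the wedge product with $x$, we see that $\sigma^k$ divides $G$. Hence $k\le g$.
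\end{proof}

\subsection{Slices}
Let $\Lambda\subset\check\PP^N$ be a general linear space of dimension $w+1\geq3$. By the Bertini theorems, $\pi$ is transversal to $\Lambda$, and the \emph{slice} $Z=\pi^{-1}(\Lambda)$ is a smooth variety of dimension $w$. It maps birationally onto $X^\vee\cap\Lambda$, and the restrictions of $R$ and $D$ keep their multiplicities.

Choose affine coordinates $t=(t_0,\dots,t_w)$ on $\Lambda$ centered at a point $o$, and let $Z^\circ\subset Z$ be the preimage of this chart. By transversality, $x^\perp\cap\Lambda$ is a hyperplane of $\Lambda$ for each $(x,\xi)\in Z^\circ$. Its direction defines a morphism $y:Z^\circ\to\PP^w$, with $y^*\cO(1)=h$ and $y\cdot dt=0$.

\begin{lemma}\label{lem_slice}
\begin{enumerate}
\item The map $(t,y)$ is an immersion. If $dt$ vanishes at all points of a curve in $\pi^{-1}(o)$, then $K_Z\equiv-(w+1)h$ on this curve.
\item On $Z^\circ$ we have $D\sim-h$ and $R-D\sim K_Z$.
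\item Let $S\subset X^\vee$ be a subvariety of codimension $w+1$ in $\check\PP^N$. If $\Lambda$ is general and $o\in\Lambda\cap S$, then the reduced fiber $\pi^{-1}(o)\subset X$ lies in a linear space of dimension $w$, which $y$ identifies with $\PP^w$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Complete $t$ to coordinates $(t,t')$ with $\Lambda=\{t'=0\}$, and let $(y,y')$ be the dual coordinates. The cone over $I$ in $T^*\check\PP^N$ is Lagrangian. So a tangent vector $v$ to it killed by $dt$, $dt'$ and $dy$ satisfies $dy'(v)\cdot dt'=0$ on the whole tangent space. As $dt'$ is surjective, $v=0$. Thus $(t,y)$ is an immersion, and $y$ is \'etale wherever $dt=0$.

(2) The class $L$ is trivial on $Z^\circ$, so $D\sim-h$. Moreover $R$ is the divisor of the determinant of $dt:T_Z\to y^\perp$, and $\det y^\perp=-h$.

(3) By generic smoothness, at a general point $(x,o)$ of any component of the fiber we have $T_oS\subset\im d\pi\subset T_o(x^\perp)$. So the fiber lies in the linear space $(T_oS)^\perp$, and we conclude since $\Lambda$ is transversal to $S$.
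\end{proof}

\subsection{Contracted divisors}

\begin{prop}\label{prop_contracted}
Let $E\subset I$ be a prime divisor with $\delta\ge3$, and let $\Phi$ be an irreducible component of a general fiber of $E\to\pi(E)$.
\begin{enumerate}
\item $\Phi$ is a hypersurface of degree $b\ge2$ in a linear space $\PP^{\delta+1}$, with at most isolated singularities. It is a connected component of a fiber of $\pi$, and
$$E|_\Phi=(1-b)h,\qquad K_I|_\Phi=(2b-\delta-3)h .$$
\item On the smooth locus of $\Phi$ we have $\ker\II=T_\Phi$. Moreover $\delta\le m\le\delta g$, and $m=\delta$ if and only if the Gauss map of $\Phi$ is generically finite.
\item Every other prime divisor $E'$ that meets $\Phi$ has $\delta(E')=0$.
\item We have $(m-g)(b-1)\le\delta+3-2b$. Thus $m<2g$ if $b\ge3$, and $m\le g+\delta-1$ if $b=2$.
\end{enumerate}
\end{prop}

\begin{proof}
Take a slice with $w=\delta+1$ and $o\in\Lambda\cap\pi(E)$. Then $\Phi$ is a prime divisor both in $Z$ and in $\PP^w$. Let $P$ be its equation in $\PP^w$, of degree $b$. By (B) we have $\cO_Z(-\Phi)|_\Phi=\epsilon h$ for some integer $\epsilon$. Since $\pi$ contracts $\Phi$ to a point, the Hodge index theorem on a general surface section of $Z$ gives $\epsilon\geq1$. By adjunction $K_Z|_\Phi=(b+\epsilon-w-1)h$. So by Lemma \ref{lem_slice}(1), $dt$ vanishes at only finitely many points of $\Phi$.

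\smallskip
\paragraph{\bf The Gauss map.}
Write $t=\sigma\theta$, with $\sigma$ a local equation of $\Phi$ in $Z$. Along $\Phi$ we have $dt=\theta\,d\sigma$. Therefore $\Phi$ has isolated singularities, hence is normal, and $\theta|_\Phi$ is a section of $\cO(\epsilon)^{w+1}$ with finitely many zeros. The relation $y\cdot dt=0$ reads
$$(y\cdot\theta)\,d\sigma+\sigma\,y\cdot d\theta=0.$$
It shows first that $y\cdot\theta=\sigma u$ for a regular function $u$. Dividing by $\sigma$, it then shows that $y\cdot d\theta$, hence also $\theta\cdot dy$, vanishes as a one-form on the smooth locus of $\Phi$. So $\theta|_\Phi$ is proportional to $dP$. Both have finitely many zeros. Hence $\epsilon=b-1$, which gives $b\ge2$, and $\theta|_\Phi$ is a nonzero constant multiple of $dP$.

At a smooth point of $\Phi$, choose coordinates $(\sigma,s_1,\dots,s_\delta)$ on $Z$. The columns of $dt$ are $\theta+O(\sigma)$ and the vectors $\sigma\,\partial\theta/\partial s_i$. Together with Lemma \ref{lem_smith}, this proves (2).

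\smallskip
\paragraph{\bf The fiber near $\Phi$.}
Where $\theta\ne0$, the fiber $\{t=0\}$ coincides locally with $\Phi$. At a zero $z\in\Phi$ of $\theta$ the map $y$ is \'etale, so we may assume that $y_0=1$ and that $y_1,\dots,y_w$ are local coordinates on $Z$. The function $y\cdot t=\sigma^2u$ has differential $\sum_{i\geq1}t_i\,dy_i$. Hence $\sum_{i\geq1}\theta_i\,dy_i=2u\,d\sigma$ along $\Phi$. As $y\cdot\theta=0$ on $\Phi$, every zero of $u$ on $\Phi$ is a zero of $\theta$. These zeros are isolated and $\dim\Phi>1$, so $u(z)\ne0$. Thus $\{t=0\}\subset\{\sigma^2u=0\}=\Phi$ near $z$. This completes the proof of (1).

\smallskip
\paragraph{\bf The other divisors.}
Now $\Phi$ is a fiber of the Stein factorization of $\pi|_Z$, and $-\Phi$ is ample on it. So $-\Phi$ is relatively ample over a neighborhood of its image, and every contracted curve over this neighborhood lies in $\Phi$. If $\delta(E')>0$, then $E'\cap Z$ is a divisor covered by contracted curves and not containing $\Phi$. So it does not meet $\Phi$, which is (3).

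By (3) and Lemma \ref{lem_smith}, the divisor $(m-g)E-(R-D)$ is effective near $\Phi$ and does not contain $\Phi$. Restricting to $\Phi$ and using Lemma \ref{lem_slice}(2), we get $(m-g)(1-b)-(2b-\delta-3)\ge0$. Since $\delta\le m$, this proves (4).
\end{proof}

When $b=2$, the fiber $\Phi$ is a quadric of rank $\delta+2$ or $\delta+1$. We call $E$ \emph{special} if it dominates $X$, and $\Phi$ is a quadric of rank at least $12$. A special divisor has $\delta\geq10$.

\begin{coro}\label{cor_nine}
If $E$ dominates $X$ and is not special, then $m\le9g$.
\end{coro}

\begin{proof}
For $\delta\le8$ apply Lemma \ref{lem_smith}. For $\delta=9$, and for $b\ge3$, apply parts (2) and (4) of the Proposition. The only remaining case is a quadric cone with $\delta=10$. Then $11\le m\le g+9$, so $g\ge2$ and $m\le9g$.
\end{proof}

\section{A characterization of quadrics}\label{sec_char}

\subsection{Euler numbers}
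Define $\mathsf E_j$ by $\sech z=\sum_{j\geq0}(-1)^j\mathsf E_jz^{2j}/(2j)!$, and put $\eta_j=\mathsf E_j/j$ for $j\ge1$. Note that $\eta_1=1$.

\begin{lemma}\label{lem_euler}
Let $k\ge2$ be an integer and $0<\mu\le k-1$. Then the coefficient of $z^k$ in $\exp(-\mu\sum_{j\ge1}\eta_jz^j)$ is negative.
\end{lemma}

\begin{proof}
Recall that $\mathsf E_j=\int_0^\infty z^{2j}\sech(\pi z/2)\,dz$. By the Cauchy--Schwarz inequality this sequence is log-convex, and hence so is $(\eta_j)$. In particular $\eta_i\eta_j\le\eta_{i+j-1}$. Integrating twice by parts and using $\sech''\le\sech$, we get $(2j+1)(2j+2)\mathsf E_j\le\frac{\pi^2}4\mathsf E_{j+1}$. Therefore $\eta_{j+1}\ge j^2\eta_j$.

Put $l=k-1$ and $(l)_i=l(l-1)\cdots(l-i+1)$, and expand the exponential. The linear term contributes $-\mu\eta_k$. For $1\le i\le l$, the contribution of the power $i+1$ has absolute value at most
$$\frac{\mu^{i+1}}{(i+1)!}\binom li\eta_{k-i}
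\le\mu\eta_k\,\frac{l^i}{(l)_i\;i!\,(i+1)!}
\le\mu\eta_k\,\frac{i^i}{(i!)^2\,(i+1)!}
\le\frac{\mu\eta_k}{(i+1)!}.$$
The Lemma follows since $\sum_{i\ge1}1/(i+1)!<1$.
\end{proof}

\subsection{Entry loci}

\begin{lemma}\label{lem_entry}
Let $W\subset\PP(T)$ be a smooth variety of codimension $c\geq1$ whose secant lines fill $\PP(T)$. Let $u\in T$ be general, and let $V$ be a quotient of $T$ of dimension $2s>0$. Suppose that whenever $u=v_1+v_2$ with $v_1,v_2$ in the cone over $W$, the image of $\hT_{W,v_1}$ in $V$ has dimension at most $s$. Then $\dim W-c\le s+2$.
\end{lemma}

\begin{proof}
We may assume $\dim W\geq c$. Blow up the diagonal of $W\times W$. Let $\cS\subset T\otimes\cO$ be the rank two bundle of secant lines on this blow-up, and let $\Omega$ be the locus where $u\in\cS$. By generic smoothness, $\Omega$ is smooth of pure dimension $\dim W-c+1$, and it meets the exceptional divisor transversally, along a divisor $\cD$. The exchange of the factors is an involution $\iota$ of $\Omega$ with fixed locus $\cD$.

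Let $H_1,H_2$ be the two hyperplane classes. Since $[u]\notin W$, on $\Omega$ we have $\cS=\cO\oplus\cO(-H_i)$ for $i=1,2$. On the other hand $\det\cS=\cD-H_1-H_2$. So $H_1=H_2=\cD$, and we call this class $H$. It is ample, because the projections $\Omega\to W$ are finite.

\smallskip
\paragraph{\bf A vector bundle.}
Let $\phi:\hT_W\to V\otimes\cO_\Omega$ be the map defined by the first projection. Its rank is at most $s$ everywhere. Off $\cD$ we have $\hT_{v_1}+\hT_{v_2}=T$, because $u$ is a regular value of the addition map. So there $\phi$ has rank $s$, and its image $J$ satisfies $V=J\oplus\iota^*J$.

Near a point of $\cD$, choose an $\iota$-stable arc $z\mapsto(v(z),v(-z))$ transversal to $\cD$. The direction of $v'(0)$ is that of $u$ modulo $v(0)$. The vector $u$ is also a regular value of the natural map from the total space of $\hT_W$ to $T$. By the symmetry of the second fundamental form of $W$, this says that $T$ is spanned by a frame of $\hT_{v(z)}$ and its first derivative at $z=0$. Hence $\im\phi(0)+\im\phi'(0)=V$.

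Along the arc, factor $\phi(z)=j(z)\psi(z)$, where $j(z):\CC^s\to V$ is injective for all small $z$. We get
$$V=\im j(0)+j'(0)(\im\psi(0)).$$
So $\psi(0)$ is surjective, and $j'(0)$ induces an isomorphism $\CC^s\to V/\im j(0)$. Therefore $J=\im\phi$ is a subbundle of rank $s$ on all of $\Omega$, and the map $\iota^*J\to V/J$ is a local equation of $\cD$ times an isomorphism. We obtain an exact sequence
$$0\longrightarrow J\longrightarrow V\otimes\cO_\Omega\longrightarrow\iota^*J\otimes\cO(H)\longrightarrow0 .$$

\paragraph{\bf Its Chern classes.}
Combining this sequence with its pull-back by $\iota$ gives $(1-e^{2H})\ch(J)=2s(1-e^H)$. Let $A$ be the quotient of $H^{\rm ev}(\Omega,\QQ)$ by the annihilator of $H$. In this graded ring,
$$e^{H/2}\ch(J)=s\sech(H/2).$$
If $\alpha_1,\dots,\alpha_s$ are the Chern roots of $J$, this gives the power sums of the classes $2\alpha_i+H$. Newton's identities then yield
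$$\prod_{i=1}^s(1+2\alpha_i+H)=\exp\Big(-\frac s2\sum_{j\geq1}\eta_j(-H^2)^j\Big)\quad\text{in }A.$$
Take $k=\lceil s/2\rceil+1$. The left hand side has no term of degree $2k>s$. By Lemma \ref{lem_euler} we must have $H^{2k}=0$ in $A$. As $H$ is ample, this means that $\dim\Omega\le2k\le s+3$.
\end{proof}

\subsection{The characterization}

\begin{prop}\label{prop_char}
Let $M$ be a smooth projective subvariety with $\Pic M=\ZZ H$ and $2\ch_2(\hT_M)=-H^2$. If
$$\dim M\ge\tfrac52(a(M)-1)+8,$$
then $a(M)=1$ and $M$ is a quadric.
\end{prop}

\begin{proof}
We have $a(M)\ge1$, since otherwise $\hT_M$ would be trivial. By (F) and (A), the variety $M_1=\cL(M)$ is nondegenerate with Picard group $\ZZ H$. Put $c=a(M_1)$. By (G) we have $a(M)=2c-1$, so $M_1$ has codimension $2c-1$ and dimension at least $3c+3$.

Let $T$ be the tangent space of $M_1$ at a general point, and let $W=\cL(M_1)\subset\PP(T)$. By (F), $W$ is smooth and nondegenerate, of codimension $c$, and
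\begin{equation}\label{eq_W}
\dim W\ge2c+2 .
\end{equation}
By (D) its secant lines fill $\PP(T)$.

The partial derivatives of a cubic in the third fundamental form of $M_1$ belong to the second fundamental form \cite[\S1]{GH}. Such a cubic is singular along $W$, so it contains every secant line and is zero. Hence $M_1$ lies in its second osculating space. Since $M_1$ is nondegenerate, its second fundamental form is a surjection
$$\beta:S^2T\longrightarrow U,\qquad\dim U=2c-1,$$
onto the normal space. Note that $\beta(v,\hT_{W,v})=0$ for $v\in W$.

Suppose that $c\ge2$, and let $u\in T$ be general. We construct a quotient $V$ as in Lemma \ref{lem_entry}, with $1\le s\le c-1$. This will contradict \eqref{eq_W}. Write $u=v_1+v_2$ as in the Lemma, and $\hT_i=\hT_{W,v_i}$.

Assume first that $\beta(u,\cdot):T\to U$ is surjective. Let $V=U/\CC\beta(u,u)$, which has dimension $2c-2$. We have $\beta(u,\hT_1)\subset\beta(v_2,T)$. The latter space has dimension at most $c$, and it contains $\beta(u,u)=2\beta(v_1,v_2)\ne0$. So the image of $\hT_1$ in $V$ has dimension at most $s=c-1$.

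Otherwise some nonzero quadric $q$ containing $W$ has $u$ in its kernel. Let $V=T/\ker q$. We have $q(v_1,\hT_1)=0$ and $q(v_1,\hT_2)=q(u-v_2,\hT_2)=0$. Since $\hT_1+\hT_2=T$, the quadric $q$ is singular at $v_1$, and likewise at $v_2$. A quadric containing $W$ and singular at $v_i$ contains $\hT_i$. So the images of $\hT_1$ and $\hT_2$ are isotropic subspaces spanning $V$. Thus $\dim V=2s>0$, and both have dimension $s$. For a general decomposition, $u$ lies in $\ker q$ but not in $\hT_1$, whence $s=\codim(\hT_1+\ker q)\le c-1$.

Therefore $c=1$ and $a(M)=1$. We conclude by (I).
\end{proof}

\section{Contact quadrics of large dimension}\label{sec_quadrics}

We return to the setting of Section \ref{sec_conormal}. The goal of this section is the following statement.

\begin{theorem}\label{thm_special}
If $I$ contains a special divisor $E$, then $X$ is a quadric fibration over a base of dimension $(n-\delta)/2$. Moreover $E$ is the only special divisor, and $\deg_pE=1$.
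\end{theorem}

Put $\Sigma=\pi(E)$. Since $\codim X\geq3$, the general fiber of $E\to X$ has positive dimension, so $\dim\Sigma\geq1$.

\subsection{An extremal contraction}
Let $Q=\Phi$ be one of the quadrics of Proposition \ref{prop_contracted}, and let $\ell$ be a line in its smooth locus. Along $\ell$, the form $\II$ gives an isomorphism $N_{Q/X}\cong N_{Q/X}^*(1)$. Hence
\begin{equation}\label{eq_degrees}
\tau:=-K_X\cdot\ell=\frac{n+\delta}2,\qquad E\cdot\ell=-1,\qquad K_I\cdot\ell=1-\delta .
\end{equation}
These lines cover a dense subset of $X$, so (H) gives a contraction $\varphi:X\to Y$.

Let $f$ be the Stein factorization of $(\varphi\circ p,\pi):I\to Y\times X^\vee$. Since $I$ is a projective bundle over $X$, the curves contracted by $f$ are exactly those numerically proportional to $\ell$. They all lie in $E$. So $f$ is birational with exceptional locus $E$, and the general fibers of $f|_E$ are the quadrics $Q$.

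\begin{lemma}\label{lem_jump}
If $B$ is a prime divisor of $E$, then $\pi(B)$ has codimension at most one in $\Sigma$.
\end{lemma}

\begin{proof}
Suppose not, and take a slice $Z$ with $w+1=\codim\pi(B)\geq\delta+4$. Then $w\ge13$. The divisor $E\cap Z$ is irreducible, with image of dimension at least two. Let $\Psi$ be a component of $B\cap Z$. It is a component of a fiber of $\pi|_E$, and it has codimension two in $Z$. By Lemma \ref{lem_slice}(3) it also has codimension two in $\PP^w$. By (C), its cohomology in degrees two and four is spanned by $h$ and $h^2$.

Every point of $E$ lies on a plane $\Pi\subset E$ which is a limit of planes in general quadrics $Q$. Such a plane is contracted by $f$. For a general point of $\Psi$, it must lie in $\Psi$. As $H^2(\Psi,\QQ)$ has rank one, $f$ contracts $\Psi$ to a point. Moreover a general $Q$ is disjoint from $B$, so the class $[B]\in H^4(I,\QQ)$ vanishes on $\Pi$. As $H^4(\Psi,\QQ)$ has rank one, we get $[B]|_\Psi=0$.

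Let $Z_4\subset Z$ be a fourfold cut out by general very ample divisors. The only exceptional divisor of $f|_{Z_4}$ is $E\cap Z_4$, whose image has dimension at least two. But $B\cap Z_4$ is a surface with finite image and self-intersection zero. This contradicts (E).
\end{proof}

\subsection{Degenerations in codimension one}\label{sec_degen}
Let $E^\circ$ be the set of points $(x,\xi)\in E$ with the following property: the reduced fiber of $f$ through $(x,\xi)$ is a quadric of dimension $\delta$ and corank at most two, it is smooth at $x$, and its tangent space at $x$ is $\ker\II_\xi$.

\begin{lemma}\label{lem_good}
The complement of $E^\circ$ has codimension at least two in $E$.
\end{lemma}

\begin{proof}
Take a slice with $w=\delta+2$. Then $E_Z=E\cap Z$ is integral of dimension $\delta+1$. Let $E_Z\to\Gamma$ be the Stein factorization of $f|_{E_Z}$, where $\Gamma$ is an integral curve. Let $Q_0$ be any scheme-theoretic fiber. We will show that $Q_0$ is a quadric of corank at most two, and that $\ker\II=T_{Q_0}$ on its smooth locus. Then $E_Z\setminus E^\circ$ has dimension at most one. This suffices, since by Lemma \ref{lem_jump} the slice meets a dense open subset of any given divisor of $E$ in dimension $\delta$.

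\smallskip
\paragraph{\bf The fiber is a quadric.}
Let $A$ be the local ring of $\Gamma$ at the image of $Q_0$, and $E_A$ the corresponding localization of $E_Z$. By \eqref{eq_degrees} and relative Kawamata--Viehweg vanishing, $\cO_Z(jh)$ and $\cO_Z(jh-E_Z)$ have no higher direct images under $f$ for $j\ge1-\delta$. So $H^i(E_A,\cO(jh))=0$ for $i>0$ and $j\ge1-\delta$.

A general linear projection gives a finite morphism $\rho:E_A\to\PP_A^\delta$ of generic degree two. The sheaf $\cG=\rho_*\cO/\cO$ satisfies $H^*(\cG(j))=0$ for $1-\delta\le j\le0$. By Beilinson's resolution, $\cG\cong\cM\otimes_A\cO(-1)$ for a finite $A$-module $\cM$ of generic rank one. Let $s\geq1$ be its minimal number of generators. Restricting to the closed fiber, we get an exact sequence
$$0\longrightarrow\cO_{\PP^\delta}\longrightarrow\rho_*\cO_{Q_0}\longrightarrow\cO(-1)^s\longrightarrow0 .$$
So $Q_0$ is Cohen--Macaulay of degree $s+1$, and its general curve section $C_0$ has $\chi(\cO_{C_0})=1$.

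Since $1-\delta\ne-(w+1)$, Lemma \ref{lem_slice}(1) shows that $dt$ vanishes at only finitely many points of $Q_0$. At the other points $Q_0$ has embedding dimension at most $\delta+1$, so it is Gorenstein. Thus $\omega_{Q_0}$ restricts to a line bundle on a general hyperplane section of $Q_0$.

The components of $Q_0$ are components of limits of quadrics, hence are linear spaces or quadrics of dimension $\delta$. Their union is connected, and two of them that meet do so in dimension at least $\delta-2$, because $Z$ is smooth. By (B), our line bundle is therefore numerically an integer multiple of $h$. It follows that $s+1$ divides $\deg\omega_{C_0}=-2$. So $s=1$ and $\cM\cong A$. This means that $\rho$ is a flat double cover, and that $E_A$ is a flat family of quadrics in $\PP_A^{\delta+1}$.

\smallskip
\paragraph{\bf Its corank.}
Let $r$ be the embedding dimension of $A$. On $Q_0$, the sheaf $\Omega_{E_Z}$ is the cokernel of a map
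$$\kappa:\cO(-2)\longrightarrow\Omega_{\PP^{\delta+1}}\oplus\cO^r .$$
It is also a quotient of $\Omega_Z$, which has rank $\delta+2$. If $r\ge2$, then $r=2$, the map $\kappa$ vanishes nowhere, and its cokernel is $\Omega_Z$. On a line this gives $K_Z\cdot\ell=-\delta$, contradicting \eqref{eq_degrees}. So $r=1$.

If the vertex of $Q_0$ had dimension at least two, $\kappa$ would vanish along a curve in it. On this curve we would have $\Omega_Z\cong\Omega_{\PP^{\delta+1}}\oplus\cO$, again contradicting \eqref{eq_degrees}. So $Q_0$ has corank at most two.

\smallskip
\paragraph{\bf The kernel.}
Every smooth point of $Q_0$ lies on a line $\ell$ contained in the smooth locus. By \eqref{eq_degrees} the bundle $N=N_{Q_0/X}|_\ell$ has degree $\frac12\rk N$. The form $\II$ induces a symmetric map $N\to N^*(1)$; let $N_0$ be its kernel. Since $N/N_0$ injects into $(N/N_0)^*(1)$, we have $\deg N_0\ge\frac12\rk N_0$.

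On the other hand $\ker\II\cong\ker d\pi$, so $N_0$ injects into $N_{Q_0/Z}|_\ell$. This is an extension of $\cO(-1)$ by $\cO$, so $\deg N_0\le0$. Hence $N_0=0$, and comparing degrees we see that $N\to N^*(1)$ is an isomorphism.
\end{proof}

\subsection{A Chern character identity}
Fix a general point $x\in X$ and put $T=T_xX$. Let $\cC\subset\cL(X)$ be the locus of lines numerically equivalent to $\ell$. It is smooth of pure dimension $\tau-2\geq n/2+3$ in $\PP(T)$, hence irreducible. Its dimension exceeds its codimension by $\delta-3\ge7$. So by (A) we have $\Pic\cC=\ZZ H$, and we can write
$$c_1(\hT_\cC)=-aH,\qquad2\ch_2(\hT_\cC)=-a'H^2 .$$

\begin{lemma}\label{lem_chern}
We have $a'=1$ and $a-1\le(n-\delta)/5$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem_good}, a general curve section of $E\cap p^{-1}(x)$ lies in $E^\circ$. Let $C$ be the normalization of one of its components, and let $\lambda=\deg L|_C>0$. The kernels of the forms $\II_\xi$, for $\xi\in C$, form a subbundle $\cK\subset T\otimes\cO_C$ of rank $\delta$, and $T/\cK\cong(T/\cK)^*\otimes L$. Therefore
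$$2\deg\cK=-(n-\delta)\lambda .$$

For $\xi\in C$, let $Q_\xi$ be the fiber of $f$ through $(x,\xi)$. The lines of $\cC$ along which $\xi$ is tangent to $X$ are exactly the lines of $Q_\xi$ through $x$. They form an irreducible quadric $Q'_\xi\subset\PP(\cK_\xi)$ of rank $\rk Q_\xi-2$. These quadrics are the fibers of a divisor $\cQ\subset\PP(\cK)$, defined by a form $q:S^2\cK\to\cN$ with values in a line bundle on $C$.

Let $\delta_0\ge10$ be the generic rank of $q$, and let $\cK_0$ be its kernel. As a subsheaf of a trivial bundle, $\cK_0$ has nonpositive degree. The form induced on $\cK/\cK_0$ has nonzero determinant, so
\begin{equation}\label{eq_disc}
\delta_0\deg\cN\ge2\deg(\cK/\cK_0)\geq2\deg\cK=-(n-\delta)\lambda .
\end{equation}

Let $\cQ^\circ\subset\cQ$ be the union of the smooth loci of the fibers. Its complement has dimension at most one. A point $v\in\cQ^\circ$ over $\xi$ is a line $\ell_v$ through $x$ in the smooth locus of $Q_\xi$. The bundle $N_{Q_\xi/X}|_{\ell_v}$ is globally generated, and $\II$ identifies it with its dual twisted by $\cO(1)$. So it is $\cO(1)^i\oplus\cO^i$, and the summand $\cO(1)^i$ is maximal isotropic.

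The sequence of normal bundles of $\ell_v\subset Q_\xi\subset X$ splits, since all summands have degree $0$ or $1$. By the description of tangent spaces in Section \ref{sec_lines}, the quotient $\hT_{\cC,v}/\hT_{Q'_\xi,v}$ is therefore a maximal isotropic subspace of $T/\cK_\xi$. These subspaces form a bundle $J$ on $\cQ^\circ$, and we have exact sequences
$$0\to J\to T/\cK\to J^*\otimes L\to0,\qquad
0\to\hT_{Q'}\to\cK\to\cN(H)\to0 .$$
In particular $[J]=[\hT_\cC]-[\cK]+[\cN(H)]$ in K-theory.

Classes of degree two pulled back from $C$ vanish. So the first sequence gives $2\ch_2(J)=c_1(J)L$, that is,
$$(1-a')H^2+2H\,c_1(\cN)=(1-a)HL\qquad\text{on }\cQ^\circ .$$
Restricting to a plane in a fiber, we get $a'=1$. Then we restrict to the surface cut on $\cQ$ by $\delta-3$ general members of $|H|$, which lies in $\cQ^\circ$, and get $2\deg\cN=(1-a)\lambda$. Together with \eqref{eq_disc}, this yields $a-1\le2(n-\delta)/\delta_0$.
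\end{proof}

\subsection{Proof of Theorem \ref{thm_special}}
By Lemma \ref{lem_chern},
$$\dim\cC=\frac{n-\delta}2+\delta-2\ge\frac52(a-1)+8 .$$
So $\cC$ is a quadric by Proposition \ref{prop_char}. Let $X_0$ be the fiber of $\varphi$ through $x$. By (H) it is a Fano manifold of Picard number one and index $\tau$, and $\cL(X_0)=\cC$. By (F), $\cC$ spans $\PP(T_xX_0)$, so $\dim X_0=\dim\cC+2=\tau$. By (I), $X_0$ is a quadric. Hence $\varphi$ is a quadric fibration, with $\dim Y=n-\tau=(n-\delta)/2$.

Let $q_0$ be an equation of $\cC$ in $\PP(T_xX_0)$. For $\xi\in p^{-1}(x)$, the restriction of $\II_\xi$ to $T_xX_0$ is $\alpha(\xi)q_0$ for a linear form $\alpha$. This form is nonzero, because a general $\II_\xi$ is nondegenerate and $\tau>n/2$. If $(x,\xi)\in E^\circ$, the kernel of $\II_\xi$ is a nonzero subspace of $T_xX_0$, so $\alpha(\xi)=0$. Thus $E\cap p^{-1}(x)$ is the hyperplane $\{\alpha=0\}$, and $\deg_pE=1$.

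A second special divisor would give a component of $\cL(X)$ of dimension at least $n/2+3$. This component meets $\cC$, so it equals $\cC$. It therefore defines the same form $\alpha$, and the divisor is $E$. \qed

\section{The main statement}\label{sec_main}

\begin{theorem}\label{thm_main}
Let $X\subset\PP^N$ be a smooth nonlinear variety of dimension $n$ and codegree $d^*$. Then at least one of the following holds:
\begin{enumerate}
\item $n-\df X\le9(d^*-1)$;
\item $\df X=0$, and $X$ is a quadric fibration with fibers of dimension at least $n/2+5$, over a base of dimension at most $\frac92(d^*-2)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose first that $\df X=0$. If there is no special divisor, then (1) follows from \eqref{eq_count} and Corollary \ref{cor_nine}. Otherwise Theorem \ref{thm_special} applies. Let $E$ be the unique special divisor, which has $\deg_pE=1$. Proposition \ref{prop_contracted} gives $g\ge1$ and $m\le g+\delta-1$. Applying Corollary \ref{cor_nine} to the other divisors, we get
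$$n\le g+\delta-1+9(d^*-1-g)\le\delta+9(d^*-2).$$
Since $\dim Y=(n-\delta)/2$ and $\delta\geq10$, we are in case (2).

Suppose now that $\df X>0$. Let $X_1$ be a general linear section of codimension $\df X$, and $n_1$ its dimension. Its dual is a general projection of $X^\vee$, and is a hypersurface of degree $d^*$ \cite{Ein,Te}. By \cite[Theorem 2.4]{Ein}, $X$ is covered by lines of anticanonical degree $(n+\df X+2)/2$. So $\cL(X_1)\subset\PP^{n_1-1}$ has a component of dimension $(n_1-2)/2\geq0$. If $X_1$ were in case (2), then $\cL(X_1)$ would have another component of dimension at least $n_1/2+3$. The two would meet, contradicting the smoothness of $\cL(X_1)$. Hence $n_1\le9(d^*-1)$.
\end{proof}

This contains Theorem \ref{thm_intro}.

\begin{proof}[Proof of Corollary \ref{cor_finite}]
Keep the notation above, with $X_1=X$ if $\df X=0$. The Theorem bounds $n_1$. On the conormal variety of $X_1$, the classes $h$ and $L$ are nef and $(d^*-1)L-h$ is effective. Replacing the factors $h$ in $\deg X_1=h^{n_1}L^{\dim I-n_1}$ one at a time, we get
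$$\deg X=\deg X_1\le d^*(d^*-1)^{n_1}.$$
Since $X$ is nondegenerate, this bounds its codimension, and then its defect by (D). So $n$, $N$ and $\deg X$ are all bounded in terms of $d^*$, and $X$ belongs to one of finitely many Chow varieties.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_sing}]
The dual of a smooth hypersurface of degree at least three is singular. So $X^\vee$ is singular, and passing to a cone does not change the codimension of its singular locus. We may thus use the setting of Section \ref{sec_conormal}.

Let $E$ be a component of $R$ that dominates $X$. Then $g\geq1$ by Lemma \ref{lem_smith}, so $X^\vee$ is singular along $\pi(E)$. This has codimension $\delta+1$ in $X^\vee$, and we are done if $\delta\le9$.

Assume $\delta\geq10$. If $\Phi$ is not a smooth quadric, then either $b\ge3$, or $\Phi$ is a quadric cone and $g\ge2$ by parts (2) and (4) of Proposition \ref{prop_contracted}. In both cases $(D-gE)|_\Phi=(g(b-1)-1)h$ is nonzero. So another component of $D$ meets $\Phi$. By part (3) of the Proposition, $X^\vee$ is singular in codimension one.

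There remains the case where every such $E$ is special, with $\Phi$ smooth. Theorem \ref{thm_special} and \eqref{eq_count} then give $n=m=\delta$. So $X=\Phi$ is a quadric, which was excluded.
\end{proof}

\section{Explicit examples and perspectives}\label{sec_examples}

\subsection{Closed orbits}
Table \ref{tab_ex} lists some classical closed orbits in projectivized $\theta$-representations, all coming from $\ZZ$-gradings; see \cite{Te}. The last line shows that the constant $9$ cannot be lowered. The quartic dual to the Freudenthal variety has dimension $54$ and a singular locus of dimension $44$, so Corollary \ref{cor_sing} is optimal too. The first three lines show that no bound sublinear in $d^*$ can hold.

\begin{table}[h]
\centering
\caption{Homogeneous varieties of small codegree}\label{tab_ex}
\begin{tabular}{c|c|c|c}
$X$ & $\dim X$ & $d^*$ & $\dim X/(d^*-1)$\\
\hline
$v_2(\PP^{k-1})$ & $k-1$ & $k$ & $1$\\
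$\PP^{k-1}\times\PP^{k-1}$ & $2k-2$ & $k$ & $2$\\
$G(2,2k)$ & $4k-4$ & $k$ & $4$\\
$E_6/P_1$ & $16$ & $3$ & $8$\\
$LG(3,6)$ & $6$ & $4$ & $2$\\
$G(3,6)$ & $9$ & $4$ & $3$\\
$OG(6,12)_+$ & $15$ & $4$ & $5$\\
$E_7/P_7$ & $27$ & $4$ & $9$
\end{tabular}
\end{table}

\subsection{Counterexamples}
Neither restriction in Theorem \ref{thm_intro} can be removed. Ottaviani, Sodomaco and Ventura \cite{OSV} showed that the codegree of the product of a fixed variety with a smooth quadric is eventually independent of the dimension of the quadric. So quadric fibrations over arbitrary smooth bases do violate the inequality. Theorem \ref{thm_main} is a converse of sorts to this stabilization. Smoothness is needed as well: the dual of a smooth cubic hypersurface has codegree three in every dimension.

\subsection{Perspectives}
We have not determined the cases of equality in Theorem \ref{thm_intro}. We expect the Freudenthal variety to be the only one that is not a quadric fibration. Table \ref{tab_ex} also suggests that, in large dimension, the constant $9$ can be replaced by $4$. Proving this by our method would require a description of the contracted divisors swept out by quadrics of dimension five to nine, which is where the exceptional groups appear.

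\end{document}
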